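\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\SO}{\mathrm{SO}}

\title[Rigidity of eigenvalue multiplicities]{Rigidity and \L ojasiewicz inequalities for the eigenvalue multiplicities of the round two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yau asked whether a metric on $S^2$ whose Laplace eigenvalues have multiplicities $1,3,5,\dots$ must be round. We prove that this holds for all metrics near the round one, with no symmetry assumption. The proof gives a \L ojasiewicz inequality, with nearly optimal exponent, that bounds the distance to the round metric by the widths of finitely many eigenvalue clusters.
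\end{abstract}
\maketitle

\section{Introduction}

Let $g$ be a smooth metric on $S^2$, with Laplace eigenvalues $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$. We call $\lambda_{\ell^2},\dots,\lambda_{\ell^2+2\ell}$ the $\ell$th cluster. For $\ell\ge1$ we measure its width by the scale invariant quantity
\begin{equation}
w_\ell(g)=\frac{\lambda_{\ell^2+2\ell}-\lambda_{\ell^2}}{\lambda_{\ell^2}}.
\end{equation}
For the unit round metric $g_0$, the $\ell$th cluster is the single eigenvalue $c_\ell=\ell(\ell+1)$, so every width vanishes. Yau \cite[Problem 41]{Y93} asked whether the resulting multiplicities $1,3,5,\dots$ characterise the round sphere. Nothing is assumed about the values of the eigenvalues.

We answer this question in a neighbourhood of $g_0$. We may even ignore finitely many clusters.

\begin{theorem}\label{thm:main}
For each $k\ge1$ there exists $\epsilon>0$ with the following property. If $g$ is a smooth metric on $S^2$ with $\|g-g_0\|_{C^{50}}<\epsilon$, and $w_\ell(g)=0$ for all $\ell\ge k$, then $g$ has constant curvature.

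In particular, a metric close to $g_0$ whose eigenvalues have multiplicities $1,3,5,\dots$ is round.
\end{theorem}

To our knowledge, this conclusion was previously known only for surfaces of revolution \cite{E92,Z96}. We deduce it from a quantitative statement. Let $V_n$ denote the spherical harmonics of degree $n$. After rescaling and applying a diffeomorphism, a metric near $g_0$ has the form $(1+f)g_0$ with $f$ orthogonal to $V_0\oplus V_1$.

\begin{theorem}\label{thm:quant}
Let $k\ge1$, $0<\sigma\le\frac13$, $N\ge1+15/\sigma$ and $A>0$. There exist $C,\epsilon_0>0$ with the following property. Let $g=(1+f)g_0$, where $f$ is smooth, orthogonal to $V_0\oplus V_1$, and satisfies $\|f\|_{H^N}\le A$ and $0<\|f\|_{L^2}\le\epsilon_0$. Then
\begin{equation}\label{eq:loj}
\|f\|_{L^2}^{2+\sigma}\le C\max\left\{w_\ell(g)\;:\;k\le\ell\le\|f\|_{L^2}^{-\sigma}\right\}.
\end{equation}
\end{theorem}

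This is a distance \L ojasiewicz inequality for the cluster widths. It locates a cluster that splits and bounds the splitting from below. The exponent on the left cannot be taken smaller than $2-\sigma$; see Remark \ref{rmk:sharp}.

Both theorems are local. We do not settle Yau's question for metrics far from $g_0$, and we make no claim in higher dimensions.

\subsection{Background}
When the eigenvalues themselves are known, heat invariants identify the round sphere in dimensions up to six, and show that it is spectrally isolated in every dimension \cite{T73,T80}. See \cite{GSS10} for a discussion of spectral isolation, and \cite{LWX26} for a recent rigidity theorem on $S^2$ under a curvature bound. These results all use the values of the eigenvalues.

The closest earlier work is that of Zelditch \cite{Z96}. He proved that a metric with the multiplicities of the round sphere must be Zoll, that is, all its geodesics are closed, and that its band invariants vanish. He settled the problem for real projective spaces and for surfaces of revolution. Surfaces of revolution were also treated by Engman \cite{E92}.

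The Zoll condition leaves a great deal of freedom near $g_0$. By a theorem of Guillemin \cite{G76}, every odd function on $S^2$ is tangent to a path of Zoll metrics. Thus the local problem has an infinite dimensional space of candidate deformations, which the geodesic flow cannot exclude. Odd functions play a similar role for Schr\"odinger operators on the round sphere, whose clusters were studied by Guillemin \cite{G78} and Widom \cite{W79}.

\subsection{Expansion strategy}
We adapt the method that Sun and Zhu \cite{SZ20}, following Evans, Lotay and Schulze \cite{ELS20}, used for products of spheres as self-shrinkers. One expands the equation about the symmetric solution and separates the Jacobi fields from the remaining directions. One then shows that some higher order term cannot be cancelled by any correction in the remaining directions. A uniform lower bound for this obstruction gives a \L ojasiewicz inequality.

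In our setting the equation is $w_\ell=0$ for all $\ell$. Let $\Pi_\ell$ be the orthogonal projection onto $V_\ell$. Let $G_\ell$ be the inverse of $\Delta-c_\ell$ on $V_\ell^\perp$, extended by zero on $V_\ell$. The splitting of the $\ell$th cluster is governed by the operator
\[
\Pi_\ell f\Pi_\ell+c_\ell\,\Pi_\ell fG_\ell f\Pi_\ell+\cdots
\]
on $V_\ell$, taken modulo multiples of the identity. The Jacobi fields are the odd functions. If we split $f=\phi+\psi$ into odd and even parts, then $\psi$ should be of second order, and the leading term is
\begin{equation}\label{eq:M}
M_\ell(\phi,\psi)=\Pi_\ell\psi\Pi_\ell+c_\ell\,\Pi_\ell\phi\,G_\ell\,\phi\,\Pi_\ell .
\end{equation}
We show that no choice of $\psi$ makes all of these operators scalar, unless $\phi\in V_1$. The exceptional directions $V_1$ come from M\"obius transformations.

\subsection{Technical considerations}
Three points differ from the shrinker problem.

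First, we need the second variation for all $\ell$ at once. We express it through sections $F_1,F_3,F_5,\dots$ of line bundles over $S^2$, which depend linearly on $\phi$ and do not depend on $\ell$. The formula involves only the functions $|F_d|^2$, and $\psi$ can compensate only for $|F_1|^2$. The $F_d$ are the Fourier modes of a fibrewise holomorphic solution of a transport equation. Such solutions, and the ladder operators we use to construct them, are familiar from tensor tomography \cite{GK80,SU11}.

Second, the obstruction is topological. If all the $M_\ell$ are scalar, then $|F_3|$ is constant. But $F_3$ is a section of a nontrivial line bundle, so it has a zero. Hence $F_3=0$, which means that $\phi\in V_1$.

Third, the space of Jacobi fields is infinite dimensional, and the expansion is not uniform in $\ell$. We therefore bound the obstruction on functions of degree at most $\Lambda$, with a constant polynomial in $\Lambda$. We then take $\Lambda$ to be a small negative power of $\|f\|_{L^2}$. This trades derivatives for smallness, as in the interpolation argument of \cite{GL19}.

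\subsection{Organisation of the paper}
Section \ref{sec:prelim} collects facts about harmonic analysis on $S^2$ and fixes the gauge. Section \ref{sec:jacobi} expands the clusters and identifies the Jacobi fields. Section \ref{sec:second} computes the second variation, and Section \ref{sec:obs} bounds the obstruction from below. The two theorems are proved in Section \ref{sec:quant}. Appendix \ref{sec:app} proves a completeness lemma used in Section \ref{sec:obs}.

\section{Preliminaries}\label{sec:prelim}

Integrals over $S^2$ and $\SO(3)$ are taken with respect to the invariant probability measures, and $\Delta\ge0$ is the Laplacian of $g_0$. The symbol $\|\cdot\|$ denotes an $L^2$, $\ell^2$ or operator norm. For a self-adjoint operator $M$ on $V_\ell$ we put
\[
\|M\|_0=\min_{\mu\in\mathbb R}\|M-\mu\|.
\]
We write $c_j=j(j+1)$ for every integer $j$.

Let $\Theta^{(L)}$ be the component in $V_L$ of a function $\Theta$. If $P_L$ is the Legendre polynomial, then $\Theta^{(L)}(p)=(2L+1)\int\Theta(x)P_L(p\cdot x)\,dx$. Hence
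\begin{equation}\label{eq:sup}
\|\Theta^{(L)}\|_\infty\le(2L+1)\|\Theta\|_{L^1},\qquad
\|\Theta^{(L)}\|_\infty\le\sqrt{2L+1}\,\|\Theta^{(L)}\|.
\end{equation}
We say that $\Theta$ has degree at most $\Lambda$ if $\Theta^{(L)}=0$ for $L>\Lambda$.

\subsection{Ladder operators}
View $\SO(3)$ as a circle bundle over $S^2$ by $\gamma\mapsto\gamma e_3$. Let $J_+,J_-,J_3$ be the usual complex left-invariant vector fields, with $J_3$ tangent to the fibres. They satisfy
\[
[J_3,J_\pm]=\pm J_\pm,\qquad [J_+,J_-]=2J_3,\qquad J_+^*=J_-,\qquad \overline{J_+u}=-J_-\bar u.
\]
Let $\Omega_j=\ker(J_3-j)$. Then $\Omega_0=C^\infty(S^2)$ and $\Omega_i\Omega_j\subset\Omega_{i+j}$. For $u\in\Omega_j$, the modulus $|u|$ is a function on $S^2$. Elements of $\Omega_j$ are sections of a complex line bundle of degree $\pm2j$, so \emph{every element of $\Omega_j$ with $j\neq0$ has a zero}.

The Casimir operator $J_-J_++J_3(J_3+1)$ extends $\Delta$. It splits $\Omega_j$ into eigenspaces $\Omega_j^{(n)}$, $n\ge|j|$, with eigenvalue $c_n$, and we again write $u^{(n)}$ for the components. The operators $J_\pm$ map $\Omega_j^{(n)}$ to $\Omega_{j\pm1}^{(n)}$, and
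\begin{equation}\label{eq:ladder}
J_-J_+=c_n-c_j\ \text{ on }\Omega_j^{(n)},\qquad J_+J_-=c_n-c_j\ \text{ on }\Omega_{j+1}^{(n)}.
\end{equation}
Given $v\in V_\ell$, put $a_j=\sqrt{c_\ell-c_j}$. Define $v_j\in\Omega^{(\ell)}_{-j}$ by $v_0=v$, $v_{\ell+1}=0$ and
\begin{equation}\label{eq:vj}
J_-v_j=a_jv_{j+1},\qquad J_+v_{j+1}=a_jv_j\qquad(0\le j\le\ell).
\end{equation}
These functions are matrix coefficients. For a suitably labelled orthonormal basis $Y_{-\ell},\dots,Y_\ell$ of $V_\ell$, consisting of weight vectors for the rotations about $e_3$, we have
\begin{equation}\label{eq:coef}
|v_j(\gamma)|^2=(2\ell+1)\,|\langle v,\gamma Y_j\rangle|^2 .
\end{equation}

\subsection{Test operators}
Under conjugation by $\SO(3)$, the space $\mathrm{End}(V_\ell)$ is the sum of irreducible representations of spins $L=0,\dots,2\ell$. The operators that are diagonal in the basis $Y_j$ are those fixed by the rotations about $e_3$. So each summand contains exactly one line of them, spanned by a real matrix $T=\diag(t_j)$. The Casimir equation for $T$ reads
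\begin{equation}\label{eq:rec}
(c_\ell-c_j)(t_j-t_{j+1})+(c_\ell-c_{j-1})(t_j-t_{j-1})=c_L\,t_j .
\end{equation}
The $t_j$ are discrete Chebyshev polynomials. We extend them by zero for $|j|>\ell$, and then \eqref{eq:rec} holds for all integers $j$.

From now on $L$ is even and $2\le L\le2\ell$. Then $\tr T=0$ and $t_{-j}=t_j$, and the case $j=0$ of \eqref{eq:rec} is
\begin{equation}\label{eq:t0}
c_Lt_0=2c_\ell(t_0-t_1).
\end{equation}
Neither $t_0$ nor $t_\ell$ vanishes, since otherwise the recurrence would give $T=0$. Define a sequence $b^\ell=(b^\ell_j)_{j\ge0}$, which also depends on $L$, by
\[
b^\ell_j=t_j-t_{j+1},
\]
and scale $T$ so that $\|b^\ell\|=1$. Then $b^\ell$ is supported in $[0,\ell]$, $b^\ell_\ell\ne0$, and $|t_j|\le\sqrt{\ell+1}$.

For $p=\gamma e_3\in S^2$, put $T_p=\gamma T\gamma^{-1}$. Since $T_p$ is trace-free, every self-adjoint $M$ satisfies
\begin{equation}\label{eq:test}
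|\tr(MT_p)|\le(2\ell+1)\sqrt{\ell+1}\,\|M\|_0 .
\end{equation}

\begin{lemma}\label{lem:trace}
Let $\Theta$ be a real function on $S^2$ and let $0\le j\le\ell+1$. Define an operator $B$ on $V_\ell$ by $\langle Bv,v\rangle=\int\Theta|v_j|^2$. Then
\[
\tr(BT_p)=\frac{2\ell+1}{2L+1}\,t_j\,\Theta^{(L)}(p).
\]
\end{lemma}
\begin{proof}
Both sides vanish if $j=\ell+1$. Otherwise \eqref{eq:coef} gives
\[
\tr(BT_p)=(2\ell+1)\int\Theta(\gamma e_3)\,\langle\gamma^{-1}T_p\gamma\,Y_j,Y_j\rangle\,d\gamma .
\]
The operator $\gamma^{-1}T_p\gamma$ lies in the summand of spin $L$. Its diagonal part is its orthogonal projection onto the line through $T$, which is $P_L(p\cdot\gamma e_3)\,T$. So the inner product above equals $P_L(p\cdot\gamma e_3)\,t_j$.
\end{proof}

\subsection{Conformal gauge}

\begin{lemma}\label{lem:gauge}
For each $\epsilon'>0$ there exists $\epsilon>0$ with the following property. If $g$ is smooth and $\|g-g_0\|_{C^{50}}<\epsilon$, then a constant multiple of $g$ is isometric to $(1+f)g_0$, where $f$ is smooth, orthogonal to $V_0\oplus V_1$, and $\|f\|_{C^{46}}<\epsilon'$.
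\end{lemma}
\begin{proof}
The normalised solution of the Beltrami equation depends continuously on the coefficient, as a map from $C^{m,\alpha}$ to $C^{m+1,\alpha}$ \cite{AB60,ES70}. So $g$ is isometric to $\rho g_0$, with $\rho$ smooth and close to $1$ in $C^{48}$. Now pull back by the M\"obius transformation generated by $\nabla(a\cdot x)$, where $a\in\mathbb R^3$. At $\rho=1$ and $a=0$, the centre of mass of the resulting area measure has invertible derivative in $a$. Hence a small $a$ moves the centre of mass to the origin. Finally, rescale so that the area is that of $g_0$.
\end{proof}

\section{Variation of the clusters and Jacobi fields}\label{sec:jacobi}

The eigenvalue equation of $g=(1+f)g_0$ is $\Delta u=\lambda(1+f)u$. The following form of second order perturbation theory keeps track of the dependence on $\ell$. Note that $\|G_\ell\|\le\frac1{2\ell}$.

\begin{proposition}\label{prop:taylor}
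There are absolute constants $\delta_0,C>0$ with the following property. If $\ell\ge1$ and $\delta=\|f\|_\infty\le\delta_0/\ell$, then
\begin{align}
\|\Pi_\ell f\Pi_\ell+c_\ell\Pi_\ell fG_\ell f\Pi_\ell\|_0&\le C\left(w_\ell(g)+\ell^2\delta^3\right),\label{eq:taylor}\\
w_\ell(g)&\le C\left(\|\Pi_\ell f\Pi_\ell\|+\ell\delta^2\right).\label{eq:upper}
\end{align}
\end{proposition}
\begin{proof}
We drop the subscript $\ell$. By the min-max principle, the cluster lies in $[c/(1+\delta),c/(1-\delta)]$, so $w\le C\delta$. Let $\lambda$ be an eigenvalue in the cluster, and let $\mathcal E$ be the span of the $2\ell+1$ eigenfunctions of the cluster. Each $u\in\mathcal E$ satisfies
\[
\Delta u=\lambda(1+f)u+r,\qquad\|r\|\le C\ell^2w\|u\|.
\]
Write $u=v+z$ with $v=\Pi u$. Applying $G$ and $\Pi$ to the equation gives
\begin{align}
z&=G\big((\lambda-c)z+\lambda fu+r\big),\label{eq:z}\\
(c/\lambda-1)v&=\Pi(fv)+\Pi(fz)+\Pi r/\lambda.\label{eq:v}
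\end{align}
By \eqref{eq:z}, $\|z\|\le C\ell\delta\|u\|$. For small $\delta_0$ it follows that $\|u\|\le2\|v\|$, so $\Pi:\mathcal E\to V_\ell$ is bijective. Using \eqref{eq:z} again,
\[
\|z-cG(fv)\|\le C(\ell^2\delta^2+\ell w)\|v\|.
\]
Substituting this into \eqref{eq:v} proves \eqref{eq:taylor}.

If $u$ is an eigenfunction with eigenvalue $\lambda$, then $r=0$. In that case \eqref{eq:v} gives $|c/\lambda-1|\le\|\Pi f\Pi\|+C\ell\delta^2$, which implies \eqref{eq:upper}.
\end{proof}

We call $f$ a Jacobi field if $\Pi_\ell f\Pi_\ell$ is scalar for every $\ell$.

\begin{proposition}
A function of mean zero is a Jacobi field if and only if it is odd.
\end{proposition}
\begin{proof}
If $f$ is odd, then $\Pi_\ell f\Pi_\ell=0$ by parity. Conversely, Lemma \ref{lem:trace} with $j=0$, together with $t_0\ne0$, shows that a Jacobi field has $f^{(L)}=0$ for all even $L\ge2$.
\end{proof}

\begin{remark}\label{rmk:sharp}
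Take $f$ to be a small multiple of a fixed real element of $V_3$. By \eqref{eq:upper}, the right hand side of \eqref{eq:loj} is at most $C\|f\|^{2-\sigma}$.
\end{remark}

\section{Second variation along Jacobi fields}\label{sec:second}

Let $\phi$ be a real odd function of finite degree. For odd $d\ge1$, define $F_d\in\Omega_d$ by
\begin{equation}\label{eq:F}
J_-F_1=\phi,\qquad J_-F_{d+2}=J_+F_d .
\end{equation}
These equations have unique solutions, and $F_d^{(n)}=0$ for even $n$. Indeed, by induction $J_+F_d$ has components only for odd $n\ge d+1$, hence for $n\ge d+2$. For such $n$ the map $J_-:\Omega^{(n)}_{d+2}\to\Omega^{(n)}_{d+1}$ is bijective.

\begin{lemma}\label{lem:F}
For odd $n\ge d$,
\begin{equation}\label{eq:Fnorm}
c_n^{-1}\|\phi^{(n)}\|^2\le\|F_d^{(n)}\|^2\le2^dc_n^{-1}\|\phi^{(n)}\|^2 .
\end{equation}
The function $|F_d|^2$ is even. If $\phi$ has degree at most $\Lambda$, then $|F_d|^2$ has degree at most $2\Lambda$, and $F_d=0$ for $d>\Lambda$.
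\end{lemma}
\begin{proof}
By \eqref{eq:ladder}, $\|F_1^{(n)}\|^2=c_n^{-1}\|\phi^{(n)}\|^2$, and for $n\ge d+2$,
\[
\|F_{d+2}^{(n)}\|^2=\frac{c_n-c_d}{c_n-c_{d+1}}\,\|F_d^{(n)}\|^2 .
\]
The fraction lies between $1$ and $2$. This proves \eqref{eq:Fnorm}, and the last sentence of the lemma follows.

By \eqref{eq:ladder}, $F_d^{(n)}$ is a real multiple of $J_+^d\phi^{(n)}$. So $F_d=J_+^dh$ for a real odd function $h$. Let $R$ be the half-turn about $e_1$. Right translation by $R$ covers the antipodal map and interchanges $J_+$ and $J_-$. Since $h$ is odd and real,
\[
|J_+^dh|(\gamma R)=|J_-^dh|(\gamma)=|J_+^dh|(\gamma).\qedhere
\]
\end{proof}

The next identity is the main computation of the paper.

\begin{proposition}\label{prop:identity}
For every $\ell$ and every $v\in V_\ell$,
\begin{equation}\label{eq:identity}
\langle G_\ell(\phi v),\phi v\rangle=\sum_{j=0}^{\ell}\int|F_{2j+1}|^2\left(|v_j|^2-|v_{j+1}|^2\right).
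\end{equation}
\end{proposition}
\begin{proof}
Put $s_j=(J_-F_{2j+1})v_j\in\Omega_j$, so that $s_0=\phi v$ and $s_{\ell+1}=0$. For $0\le j\le\ell$, put
\[
A_j=F_{2j+1}v_j\in\Omega_{j+1},\qquad B_j=F_{2j+1}v_{j+1}\in\Omega_j .
\]
The Leibniz rule, \eqref{eq:vj} and \eqref{eq:F} give
\begin{equation}\label{eq:s}
s_j=J_-A_j-a_jB_j,\qquad s_{j+1}=J_+B_j-a_jA_j .
\end{equation}
Take the $n$th components and subtract the squared norms. The cross terms cancel because $J_+^*=J_-$. By \eqref{eq:ladder} and $a_j^2=c_\ell-c_j$, we are left with
\begin{equation}\label{eq:tele}
\|s_j^{(n)}\|^2-\|s_{j+1}^{(n)}\|^2=(c_n-c_\ell)\left(\|A_j^{(n)}\|^2-\|B_j^{(n)}\|^2\right).
\end{equation}

Consider first $n=\ell$. Since $\phi$ is odd, $s_0^{(\ell)}=0$. So \eqref{eq:tele} gives $s_j^{(\ell)}=0$ for all $j$. For $j<\ell$ we have $a_j\neq0$, and the first equation in \eqref{eq:s} gives $\|A_j^{(\ell)}\|=\|B_j^{(\ell)}\|$. For $j=\ell$ both norms vanish, since $A_\ell\in\Omega_{\ell+1}$ and $B_\ell=0$.

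Now divide \eqref{eq:tele} by $c_n-c_\ell$, and sum over $n\ne\ell$ and $0\le j\le\ell$. The left hand side telescopes to $\langle G_\ell s_0,s_0\rangle$. By the previous paragraph, the right hand side is $\sum_j(\|A_j\|^2-\|B_j\|^2)$.
\end{proof}

We now include the even correction. Let $\psi$ be a real even function, and let $M_\ell=M_\ell(\phi,\psi)$ be as in \eqref{eq:M}. For even $L\ge2$ and $p\in S^2$, define a finitely supported sequence $\xi=\xi(L,p)$ by
\begin{equation}\label{eq:xi}
\begin{aligned}
\xi_0&=\big(|F_1|^2\big)^{(L)}(p)+\frac{2}{c_L}\psi^{(L)}(p),\\
\xi_j&=\big(|F_{2j+1}|^2\big)^{(L)}(p)\qquad(j\ge1).
\end{aligned}
\end{equation}
This sequence does not depend on $\ell$, and $\psi$ enters only its first entry.

\begin{corollary}\label{cor:pair}
For all $\ell\ge L/2$,
\[
|\langle\xi,b^\ell\rangle|\le\frac{(2L+1)\sqrt{\ell+1}}{c_\ell}\,\|M_\ell\|_0 .
\]
\end{corollary}
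\begin{proof}
By Proposition \ref{prop:identity} and Lemma \ref{lem:trace},
\[
\frac{2L+1}{2\ell+1}\tr(M_\ell T_p)=t_0\psi^{(L)}(p)+c_\ell\sum_{j=0}^\ell b^\ell_j\big(|F_{2j+1}|^2\big)^{(L)}(p).
\]
By \eqref{eq:t0}, the right hand side equals $c_\ell\langle\xi,b^\ell\rangle$. Now apply \eqref{eq:test}.
\end{proof}

\section{Second order obstruction}\label{sec:obs}

For fixed $L$, the pairings in Corollary \ref{cor:pair} determine $\xi$, and polynomially many of them suffice. This is the content of the following lemma, which is proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:basis}
Fix an even $L\ge2$. The sequences $b^\ell$, $\ell\ge L/2$, form an orthonormal basis of $\ell^2(\mathbb Z_{\ge0})$. If $L\le2\Lambda$ and $\xi$ is supported in $[0,\Lambda]$, then
\[
\|\xi\|^2\le2\sum_{L/2\le\ell\le9\Lambda^2}\langle\xi,b^\ell\rangle^2 .
\]
\end{lemma}

\begin{proposition}\label{prop:obs}
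For each $k\ge1$ there exists $C$ with the following property. Let $\Lambda\ge k$ be an integer. Let $\phi$ be odd, $\psi$ be even, and suppose that both are real, of degree at most $\Lambda$, and orthogonal to $V_0\oplus V_1$. Then
\[
\|\phi\|^2+\|\psi\|_\infty\le C\Lambda^5E,\qquad\text{where } E=\max_{k\le\ell\le9\Lambda^2}\|M_\ell(\phi,\psi)\|_0 .
\]
\end{proposition}

\begin{proof}
Constants in this proof depend only on $k$. For odd $d$ put
\[
X_d=\sum_{n\ge d}c_n^{-1}\|\phi^{(n)}\|^2,
\]
so that $X_d\le\|F_d\|^2\le2^dX_d$ by \eqref{eq:Fnorm}.

\emph{Step 1: recovering $\xi$.} Let $L$ be even with $2\le L\le2\Lambda$, and let $p\in S^2$. Put
\[
\xi'=\xi-\sum_{L/2\le\ell<k}\langle\xi,b^\ell\rangle b^\ell .
\]
This sequence is supported in $[0,\Lambda]$. By Lemma \ref{lem:basis} and Corollary \ref{cor:pair},
\[
\|\xi'\|^2\le2E^2\sum_{\ell\ge L/2}\frac{(2L+1)^2(\ell+1)}{c_\ell^2}\le CE^2 .
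\]
Since $b^\ell$ is supported in $[0,\ell]$, we have $\xi_k=\xi'_k$. Moreover, the matrix $(b^\ell_j)_{L/2\le j,\ell<k}$ is triangular with nonzero diagonal, and only finitely many such matrices occur. Therefore
\begin{equation}\label{eq:step1}
|\xi_k|\le CE,\qquad\|\xi\|\le C\Big(E+\max_{L/2\le j<k}|\xi_j|\Big),
\end{equation}
where an empty maximum is zero.

\emph{Step 2: the topological obstruction.} By Lemma \ref{lem:F}, the function $|F_{2k+1}|^2$ is even and of degree at most $2\Lambda$. Summing the first bound in \eqref{eq:step1} over $L$, we find that it differs from its mean by at most $C\Lambda E$ at every point. But $F_{2k+1}$ has a zero. So the mean is itself at most $C\Lambda E$, and
\[
X_{2k+1}\le\|F_{2k+1}\|^2\le C\Lambda E .
\]

\emph{Step 3: the low modes.} We claim that $X_3\le C\Lambda E$. For $k=1$ this is Step 2. In general we use downward induction. Let $d$ be odd with $3\le d\le2k-1$, and suppose that $X_{d+2}\le C\Lambda E$. We must bound $X_d$, and may assume that $d\le\Lambda$.

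Take $L=2d$. For $d\le j<k$, \eqref{eq:sup} gives $|\xi_j|\le C\|F_{2j+1}\|^2\le CX_{d+2}$. Hence $\|\xi\|\le C\Lambda E$ by \eqref{eq:step1}. The entry with $j=(d-1)/2$ yields
\begin{equation}\label{eq:top}
\big\|\big(|F_d|^2\big)^{(2d)}\big\|_\infty\le C\Lambda E .
\end{equation}
Write $F_d=F'+F''$ with $F'=F_d^{(d)}$. By \eqref{eq:Fnorm}, $\|F''\|^2\le CX_{d+2}$.

If $F'\ne0$, then $(|F'|^2)^{(2d)}\ne0$. To see this, write $F'(\gamma)=\langle y,\gamma y'\rangle$ with nonzero $y,y'\in V_d$. Then $|F'|^2$ is the matrix coefficient of $y\otimes\bar y$ and $y'\otimes\bar y'$. Both tensors have nonzero projection to the summand of spin $2d$, because this projection is multiplication of binary forms. A matrix coefficient of two nonzero vectors in an irreducible representation is nonzero.

As $\Omega_d^{(d)}$ is finite dimensional, it follows that $\|F'\|^2\le C\|(|F'|^2)^{(2d)}\|_\infty$. Together with \eqref{eq:top} and \eqref{eq:sup}, this gives
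\[
\|F'\|^2\le C\left(\Lambda E+\|F'\|\|F''\|+\|F''\|^2\right).
\]
Thus $X_d\le\|F'\|^2+\|F''\|^2\le C\Lambda E$, which proves the claim. Since $\phi^{(1)}=0$, we conclude that
\[
\|F_1\|^2=X_3\le C\Lambda E,\qquad\|\phi\|^2\le c_\Lambda X_3\le C\Lambda^3E .
\]

\emph{Step 4: the even part.} By Step 3 and \eqref{eq:sup}, every entry in the maximum in \eqref{eq:step1} is at most $C\Lambda E$. So $|\xi_0|\le C\Lambda E$ for all $L$ and $p$ as in Step 1. Then \eqref{eq:xi} gives
\[
\|\psi^{(L)}\|_\infty\le\frac{c_L}2\left(C\Lambda E+(2L+1)\|F_1\|^2\right)\le CL^3\Lambda E .
\]
Summing over $L\le\Lambda$ completes the proof.
\end{proof}

\section{Quantitative rigidity}\label{sec:quant}

We now compare the obstruction of Proposition \ref{prop:obs} with the remainder in Proposition \ref{prop:taylor}.

\begin{proof}[Proof of Theorem \ref{thm:quant}]
Constants may depend on $k,\sigma,N,A$. Put
\[
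\epsilon=\|f\|,\qquad\Lambda=\lceil\epsilon^{-\sigma/5}\rceil .
\]
Since $\sigma\le\frac13$, we have $\Lambda^{12}\epsilon\le C\epsilon^{1/5}$. If $\epsilon_0$ is small, then also $\Lambda\ge k$ and $9\Lambda^2\le\epsilon^{-\sigma}$.

Decompose $f=\phi+\psi+f'$, where $\phi$ and $\psi$ are the odd and even parts of $\sum_{n\le\Lambda}f^{(n)}$. By \eqref{eq:sup}, the Cauchy--Schwarz inequality and $(N-1)\sigma/5\ge3$,
\begin{equation}\label{eq:sizes}
\begin{gathered}
\|f'\|_\infty\le C\Lambda^{1-N}\|f\|_{H^N}\le C\epsilon^3,\\
\|\phi\|_\infty+\|\psi\|_\infty+\|f\|_\infty\le C\Lambda\epsilon .
\end{gathered}
\end{equation}
Let $W$ be the maximum in \eqref{eq:loj}, and let $k\le\ell\le9\Lambda^2$. Then $\ell\|f\|_\infty\le C\Lambda^3\epsilon$ is small, so Proposition \ref{prop:taylor} gives
\[
\|\Pi_\ell f\Pi_\ell+c_\ell\Pi_\ell fG_\ell f\Pi_\ell\|_0\le C(W+\Lambda^7\epsilon^3).
\]
Since $\Pi_\ell\phi\Pi_\ell=0$, the operator on the left differs from $M_\ell(\phi,\psi)$ by
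\[
\Pi_\ell f'\Pi_\ell+c_\ell\Pi_\ell\big((\psi+f')G_\ell f+\phi\,G_\ell(\psi+f')\big)\Pi_\ell .
\]
By \eqref{eq:sizes} and $c_\ell\|G_\ell\|\le\ell$, this difference has norm at most $C(\epsilon^3+\Lambda^3\epsilon\|\psi\|_\infty)$. Proposition \ref{prop:obs} now yields
\[
\|\phi\|^2+\|\psi\|_\infty\le C\Lambda^5W+C\Lambda^{12}\epsilon^3+C\Lambda^8\epsilon\|\psi\|_\infty .
\]
For small $\epsilon_0$, the last term is absorbed by the left hand side. Since $\|\psi\|_\infty\le1$,
\[
\epsilon^2=\|\phi\|^2+\|\psi\|^2+\|f'\|^2\le C\Lambda^5W+C\Lambda^{12}\epsilon^3 .
\]
The last term is at most $C\epsilon^{2+1/5}$, so it can be absorbed too. Finally $\Lambda^5\le C\epsilon^{-\sigma}$, and we obtain $\epsilon^{2+\sigma}\le CW$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The widths are invariant under scaling and diffeomorphisms. By Lemma \ref{lem:gauge}, we may therefore assume that $g=(1+f)g_0$, with $f$ orthogonal to $V_0\oplus V_1$ and as small as we like in $C^{46}$. If $f\ne0$, then Theorem \ref{thm:quant} with $\sigma=\frac13$, $N=46$ and $A=1$ shows that $w_\ell(g)>0$ for some $\ell\ge k$. Hence $f=0$.
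\end{proof}

\appendix

\section{Analysis of the three-term recurrence}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:basis}]
For a real sequence $\xi=(\xi_j)_{j\ge0}$, put $\tau_j=\sum_{i\ge j}\xi_i$. Consider the quadratic form
\[
Q(\xi)=\sum_{j\ge0}c_j\xi_j^2+c_L\Big(\tfrac12\tau_0^2+\sum_{j\ge1}\tau_j^2\Big)
\]
on the space of sequences with $\sum(j+1)^2\xi_j^2<\infty$. Hardy's inequality gives $\sum\tau_j^2\le4\sum(j+1)^2\xi_j^2$. So $Q(\xi)+\|\xi\|^2$ is equivalent to the weighted square norm, and the form domain embeds compactly in $\ell^2$. Hence $\ell^2$ has an orthonormal basis of eigenvectors of $Q$.

Extend $\tau$ evenly to $\mathbb Z$, and test the eigenvalue equation against those sequences whose tail sums are coordinate vectors. These span a dense subspace of the form domain. We find that $\xi$ is an eigenvector with eigenvalue $c$ if and only if
\begin{equation}\label{eq:recc}
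(c-c_j)(\tau_j-\tau_{j+1})+(c-c_{j-1})(\tau_j-\tau_{j-1})=c_L\tau_j\qquad(j\in\mathbb Z).
\end{equation}
By \eqref{eq:rec}, each $b^\ell$ with $\ell\ge L/2$ is an eigenvector with eigenvalue $c_\ell$. We show that there are no others. Let $\tau$ be an even solution of \eqref{eq:recc} with $\tau_j\to0$.

Suppose that $c\ne c_j$ for all $j\ge0$. Then even solutions are determined by $\tau_0$. The operator on the left of \eqref{eq:recc} preserves even polynomials in $j$, and sends $j^m$ to $c_mj^m$ plus terms of lower degree. So there is an even polynomial solution of degree $L$, and $\tau$ is a multiple of it. Since $\tau_j\to0$, we get $\tau=0$.

Suppose instead that $c=c_\ell$. Summing \eqref{eq:recc} from $\ell+1$ to $j$ gives
\[
(c_j-c_\ell)(\tau_{j+1}-\tau_j)=c_L\sum_{i=\ell+1}^j\tau_i\qquad(j>\ell).
\]
If $\tau_{\ell+1}\neq0$, then by induction $|\tau_j|$ increases for $j>\ell$, which is impossible. So $\tau_{\ell+1}=0$, and then $\tau_j=0$ for all $j>\ell$. Thus $\diag(\tau_j)$ is an element of $\mathrm{End}(V_\ell)$ with Casimir eigenvalue $c_L$. Either it is zero, or $L\le2\ell$ and it is a multiple of $T$.

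This proves that the $b^\ell$ form an orthonormal basis, and that
\[
Q(\xi)=\sum_{\ell\ge L/2}c_\ell\langle\xi,b^\ell\rangle^2 .
\]
Now let $\xi$ be supported in $[0,\Lambda]$, with $L\le2\Lambda$. Then $\tau_j^2\le(\Lambda+1)\|\xi\|^2$, and $\tau_j=0$ for $j>\Lambda$. Therefore
\[
Q(\xi)\le(1+c_L)(\Lambda+1)^2\|\xi\|^2\le36\Lambda^4\|\xi\|^2 .
\]
Since $c_\ell>81\Lambda^4$ for $\ell>9\Lambda^2$, those indices account for at most half of $\|\xi\|^2$.
\end{proof}

\end{document}
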